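# Regularization of arbitrary matrices by arbitrarily small noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $N\times N$ matrix with i.i.d. entries of mean zero and variance one. We give an explicit deterministic equivalent for the eigenvalue distribution of $M+\sigma N^{-1/2}X$, which does not depend on the law of the entries. If that law has no atoms, the matrix $M=M_N$ and the noise level $\sigma=\sigma_N>0$ are unrestricted. If it has atoms, $\sigma$ may still be arbitrarily small, and we require $\|M\|+\sigma\le e^{o(N)}$. This bound on $\|M\|$ is sharp. For entries with a bounded density and four moments, the error is $O(\log N/N)$, uniformly in $M$ and $\sigma$. As a corollary, the theorem of Feldheim, Paquette and Zeitouni on Jordan matrices holds for all block structures, all vanishing noise levels and all such noise laws, and it is stable under conjugation.

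## 1. Introduction

Throughout, $\xi$ is a fixed real or complex random variable with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$, and $X$ is an $N\times N$ matrix of independent copies of $\xi$. For a deterministic $M\in\mathbb C^{N\times N}$ and $\sigma>0$, put
$$Y=M+\sigma N^{-1/2}X,$$
and let $L_Y$ be the empirical measure of the eigenvalues of $Y$. We write $s_j(\cdot)$ for singular values, $J_n$ for the nilpotent Jordan block of size $n$, and $m_{c,r}$ for the uniform law on the circle $|z-c|=r$. We also write
$$U_\mu(z)=\int\log|z-w|\,d\mu(w),\qquad Q(\zeta,r)=\sup_{w\in\mathbb C}\mathbb P(|\zeta-w|\le r).$$
Constants $C,c>0$ depend only on the law of $\xi$ unless stated otherwise.

### Known results

Following Śniady [12] and Guionnet–Wood–Zeitouni [6], Feldheim, Paquette and Zeitouni [5] considered Gaussian noise, $\sigma=N^{1/2-\gamma}$ with $\gamma>1/2$, and $M=\bigoplus_{i\le\ell}(c_i+J_{n_i})$. They proved that $L_Y$ is asymptotic to
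$$\mu_N=\sum_{i\le \ell}\frac{n_i}{N}\,m_{c_i,\sigma^{1/n_i}}.\tag{1}$$
They assumed that the $c_i$ are bounded, that $\ell=o(N)$, and, for $\gamma\le1$, a geometric condition on the large blocks. They asked about removing the last two assumptions, about non-Gaussian noise, and about matrices not in Jordan form. They identified the main obstacle for non-Gaussian noise as the lack of a lower bound on $|\det(A+X)|$ without any bound on $\|A\|$.

The strongest results I know for general $M$ are the following.

* For fixed $\sigma$ and $\|M\|_{HS}^2=O(N)$, Tao, Vu and Krishnapur [15] proved that $L_Y$ is asymptotically independent of the law of $\xi$.
* For complex Gaussian noise and polynomially small $\sigma$, Basak, Paquette and Zeitouni [1, Theorem 2.1] found a deterministic equivalent in terms of the singular values of $M-z$. They allow $O(N/\log N)$ small singular values.
* For general noise, Vogel and Zeitouni [16] found such an equivalent when $\|M\|$ and $1/\sigma$ are polynomially bounded and there are $o(N/\log N)$ small singular values. This excludes the regime of [5] in which the limit depends on $\gamma$. A related replacement principle is in [2].
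* Wood [17] proved universality for polynomially small $\sigma$ under a stability hypothesis on the rows of $M-z$, which also excludes that regime. He predicted [17, Remark 4] that no condition on the size of the noise is needed.

Exponentially small noise has been studied for particular matrices, such as one Jordan block with Gaussian noise [4, 11].

### New results

Define
$$U_{M,\sigma}(z)=\frac1{2N}\log\int_0^\infty e^{-t}\prod_{j=1}^N\Big(s_j(M-z)^2+\frac{\sigma^2t}{N}\Big)dt,\qquad \nu_{M,\sigma}=\frac1{2\pi}\Delta U_{M,\sigma}.$$
We show in Section 4 that $\nu_{M,\sigma}$ is a probability measure with potential $U_{M,\sigma}$.

**Theorem 1.** Let $M_N\in\mathbb C^{N\times N}$ and $\sigma_N>0$ be arbitrary sequences. If $\xi$ has an atom, assume that
$$\log(2+\|M_N\|+\sigma_N)=o(N).\tag{2}$$

(a) For every disc $D$, $\|U_{L_{Y_N}}-U_{M_N,\sigma_N}\|_{L^1(D)}\to0$ in probability. Consequently $\int f\,d(L_{Y_N}-\nu_{M_N,\sigma_N})\to0$ in probability for every $f\in C_c(\mathbb C)$.

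(b) Suppose also that $\sigma_N\to0$ and $\frac1N\sum_j\log(1+s_j(M_N))=o(\log(1/\sigma_N))$. The second condition follows from the first if $\|M_N\|^2_{HS}=O(N)$. Then the $L^1(D)$ convergence in (a) also holds with $U_{M,\sigma}$ replaced by either of
$$V_{M,\sigma}(z)=\frac1{2N}\sum_j\log\big(s_j(M-z)^2+\sigma^2\big),\qquad T_{M,\sigma}(z)=\frac1N\sum_j\log\max\big(s_j(M-z),\sigma\big).$$

This confirms Wood's prediction and removes his stability hypothesis. For bounded $M_N$ and polynomially small complex Gaussian noise, part (b) is essentially the result of [1].

**Corollary 2.** Let $\sigma_N\to0$ at any rate. Let $M_N=\Gamma_N\mathcal J_N\Gamma_N^{-1}$, where $\mathcal J_N=\bigoplus_i(c_i+J_{n_i})$ is any Jordan matrix and $\kappa_N=\|\Gamma_N\|\|\Gamma_N^{-1}\|$ satisfies $\log\kappa_N=o(\log(1/\sigma_N))$. If $\xi$ has an atom, assume (2). Then, with $\mu_N$ as in (1), $\int f\,d(L_{Y_N}-\mu_N)\to0$ in probability for all $f\in C_c(\mathbb C)$. In particular, if $\mu_N$ converges weakly to a probability measure $\mu$, then $L_{Y_N}\to\mu$ weakly in probability.

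The next theorem supplies the determinant bound asked for in [5] and gives rates. For an $n\times n$ matrix $A$, put
$$\Phi(A)=\int_0^\infty e^{-t}\det(AA^*+t)\,dt=\sum_{j=0}^nj!\,e_{n-j}\big(s_1(A)^2,\dots,s_n(A)^2\big),$$
where $e_j$ is the $j$th elementary symmetric polynomial. For $n=N$, put
$$\rho(A)=|\det(A+X)|^2/\Phi(A).$$

**Theorem 3.**

(a) If $\xi$ has no atoms, then $\sup_{A}\mathbb P(|\log\rho(A)|>\varepsilon N)\to0$ for every $\varepsilon>0$. The supremum is over all $A\in\mathbb C^{N\times N}$.

(b) Suppose that $\mathbb E|\xi|^4<\infty$ and $Q(\xi,r)=O(r^\alpha)$ for some $\alpha>0$. (The latter holds if $\xi$ has a bounded density on $\mathbb R$ or $\mathbb C$.) Then for all $N\ge2$, all $A$, $M$ and $\sigma$, all $s\ge0$ and all $f\in C_c^2(\mathbb C)$,
$$\mathbb P\big(|\log\rho(A)|>C(\log N+s)\big)\le e^{-s},$$
$$\mathbb P\Big(\Big|\int f\,d(L_Y-\nu_{M,\sigma})\Big|>C\|\Delta f\|_{L^1}\frac{\log N+s}{N}\Big)\le e^{-s}.$$

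(c) Suppose that $\xi$ is subgaussian, possibly discrete. Fix $a>0$ and a disc $D$. There are $C$ and $N_0$, depending on $\xi,a,D$, with the following property. If $N\ge N_0$ and $\|M\|+1/\sigma\le N^a$, then with probability at least $1-N^{-a}$,
$$\Big|\int f\,d(L_Y-\nu_{M,\sigma})\Big|\le C\|\Delta f\|_\infty\frac{\log^2N}{N}\qquad\text{for all }f\in C^2_c(D).$$

The norm $\|\Delta f\|_{L^1}$ is invariant under translation and dilation. So (b) is a local law at every location and scale, for every deformation and every noise level. For $M=0$ and $\sigma=1$, local laws with a loss of $N^\varepsilon$ in place of $\log N$ go back to [3].

Finally, the restriction on $\|M_N\|$ in (2) is sharp for every law with an atom.

**Proposition 4.** Suppose that $\xi$ has an atom of mass $\pi_0$, and let $\varepsilon>0$. There are $M_N$ with $\|M_N\|\le e^{\varepsilon N}$ for large $N$, and $\sigma_N\to0$, such that:

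* with probability $\pi_0+o(1)$, all eigenvalues of $Y_N$ have modulus at most $e^{-\varepsilon/2}+o(1)$;
* with probability $1-\pi_0+o(1)$, all have modulus $1+o(1)$.

Since $0<\pi_0<1$, the measures $L_{Y_N}$ have no deterministic equivalent.

### Method

We compare $|\det(A+X)|^2$ with its mean, which is $\Phi(A)$. Minor expansions of this mean appear in [5, 1], and the integral formula appears, for instance, in [8]. Han and Song [7] recently proved circular laws for inhomogeneous matrices by comparing a determinant with its second moment at precision $e^{o(N)}$. I have seen only excerpts of [7], and they do not address vanishing noise.

Our main tool is Lemma 6. We reveal the rows in an adaptively chosen order. When $m$ rows remain, one of them always acts on the normalized conditional mean through a quadratic form of norm at most $1/m$, whatever $A$ is. Atoms matter only in the last few steps. There we use the dichotomy between spread and sparse normal vectors, familiar from Komlós's work and from [10]. We exclude sparse vectors by a deterministic area estimate in the variable $z$.

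Besides textbook facts, we use three published results.

**(KR)** *Kolmogorov–Rogozin* [9]. For independent real $\zeta_j$ and $0<r_j\le r$,
$$Q\Big(\sum\zeta_j,r\Big)\le Cr\Big(\sum r_j^2\big(1-Q(\zeta_j,r_j)\big)\Big)^{-1/2},$$
with $C$ absolute.

**(T)** *Talagrand* [13, Theorem 2.1.13]. If $g$ is a convex $1$-Lipschitz function of independent complex variables of modulus at most $\tau$, then $\mathbb P(|g-\operatorname{med}g|\ge s\tau)\le Ce^{-cs^2}$, with $C,c$ absolute.

**(TV)** *Tao–Vu* [14, Theorem 2.1]. For $a_1,a_2>0$ there are $a_3,C$, depending on $a_1,a_2,\xi$, such that $\mathbb P(s_{\min}(A+X)\le N^{-a_3})\le CN^{-a_2}$ whenever $\|A\|\le N^{a_1}$. This is used only for Theorem 3(c).

## 2. Factorization of the determinant

Call a random row vector $x$ *isotropic* if $\mathbb Ex=0$ and $\mathbb E\,x^*x=I$. If $P$ is deterministic with orthonormal columns, then $xP$ is again isotropic.

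**Lemma 5.** If $A$ is a deterministic $n\times n$ matrix and $\Xi$ has independent isotropic rows, then $\mathbb E|\det(A+\Xi)|^2=\Phi(A)$.

*Proof.* Expand the determinant and its conjugate. By independence of the rows, the expectation depends only on the numbers
$$\mathbb E(A+\Xi)_{ij}\overline{(A+\Xi)_{ik}}=A_{ij}\overline{A_{ik}}+\delta_{jk}.$$
So we may take $\Xi$ standard complex Gaussian. By unitary invariance we may then take $A=\operatorname{diag}(s_j)$. Now
$$\det(A+\Xi)=\sum_{I\subset[n]}\det\Xi_{I,I}\prod_{j\notin I}s_j.$$
The terms are orthogonal in $L^2$, and $\mathbb E|\det\Xi_{I,I}|^2=|I|!$. ∎

**Lemma 6.** Let $A$ and $\Xi$ be as in Lemma 5, of size $m$. For a row vector $y\in\mathbb C^m$, let $H_i(y)$ be the mean of $|\det|^2$ for the matrix $A+\Xi$ with its $i$th row replaced by $y$. Then $H_i$ is a positive semidefinite Hermitian form, and
$$\sum_{i=1}^m\|H_i\|\le\Phi(A),\qquad\text{where }\|H_i\|=\max_{\|y\|=1}H_i(y).$$

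*Proof.* The first claim holds because the determinant is linear in $y$.

Let the subscript $-i$ denote deletion of row $i$. Given a unit vector $y$, choose an $m\times(m-1)$ matrix $P$ such that $[\,y^*\ P\,]$ is unitary. Right multiplication by this unitary turns $y$ into $(1,0,\dots,0)$. By Lemma 5 and $PP^*\preceq I$,
$$H_i(y)=\mathbb E|\det(A_{-i}P+\Xi_{-i}P)|^2=\Phi(A_{-i}P)\le\int_0^\infty e^{-t}\det(A_{-i}A_{-i}^*+t)\,dt.$$
The determinants on the right are the principal minors of order $m-1$ of $AA^*+t$. Their sum is $\frac d{dt}\det(AA^*+t)$. Integration by parts gives $\sum_i\|H_i\|\le\Phi(A)-|\det A|^2$. ∎

Let $1\le m\le N$, and let $x=(\xi_1,\dots,\xi_N)^T$ consist of independent copies of $\xi$. An *$m$-factor* is a random variable distributed as
$$W=\|b+Bx\|^2,\qquad\text{where}\quad\|b\|^2+\|B\|_{HS}^2=1,\quad\|B\|^2\le1/m,$$
for a deterministic vector $b$ and matrix $B$. The first condition says that $\mathbb EW=1$.

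**Proposition 7.** Let $A\in\mathbb C^{N\times N}$. The rows of $X$ can be revealed one at a time, each index being determined by $A$ and the rows already revealed, so that the following holds. Let $R_m$ be the set of unrevealed indices when $m$ remain, and let $\mathcal F_m$ be the information at that time. Then
$$\rho(A)=\prod_{m=1}^NW_m,$$
where $W_m$ is $\mathcal F_{m-1}$-measurable and, conditionally on $\mathcal F_m$, is an $m$-factor.

Moreover, let $d_i$ be the distance from row $i$ of $A+X$ to the span of the other rows. For $1\le k\le N$ and $d=\min_{i\in R_k}d_i$,
$$\prod_{m\le k}W_m\ge\Big(1+\frac{\sqrt k\,(\|X\|+\sqrt k)}{d}\Big)^{-2k},\tag{3}$$
where the right side is $0$ if $d=0$.

*Proof.* Under any such adaptive rule, the unrevealed rows of $X$ remain independent with their original law, conditionally on $\mathcal F_m$. Put $Z_m=\mathbb E[\,|\det(A+X)|^2\mid\mathcal F_m]$. Then $Z_N=\Phi(A)$ and $Z_0=|\det(A+X)|^2$.

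If the revealed rows of $A+X$ are linearly dependent, then $Z_m=Z_{m-1}=0$. In this case reveal the least remaining index and set $W_m=1$. This is an $m$-factor with $B=0$.

Otherwise let $\omega>0$ be the Gram determinant of the revealed rows. Let $P$ be an $N\times m$ matrix whose columns form an orthonormal basis of their common kernel. Put $\tilde A=A_{R_m}P$ and $\tilde X=X_{R_m}P$, where the subscript selects rows. Then
$$|\det(A+X)|^2=\omega\,|\det(\tilde A+\tilde X)|^2,\qquad Z_m=\omega\,\Phi(\tilde A)>0.$$
Apply Lemma 6 conditionally to $\tilde A$ and $\tilde X$. Reveal the least $i\in R_m$ with $\|H_i\|\le\Phi(\tilde A)/m$. If $a_i$ and $x_i$ are the $i$th rows of $A$ and $X$, then
$$W_m:=\frac{Z_{m-1}}{Z_m}=\frac{H_i((a_i+x_i)P)}{\Phi(\tilde A)}.$$
This has the form $\|b+Bx_i^T\|^2$ with $\|B\|^2\le1/m$, and its conditional mean is $1$. So it is an $m$-factor. In both cases $Z_{m-1}=Z_mW_m$, which proves the factorization.

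For (3) we may assume $d>0$. Take $\tilde A$ and $\tilde X$ at $m=k$. The left side of (3) equals $|\det(\tilde A+\tilde X)|^2/\Phi(\tilde A)$.

The map $y\mapsto yP$ is the orthogonal projection that annihilates the revealed rows, followed by an isometry. Hence the $d_i$, $i\in R_k$, are also the distances from each row of $\tilde A+\tilde X$ to the span of its other rows. The columns of $(\tilde A+\tilde X)^{-1}$ therefore have norms $1/d_i$, and $s_{\min}(\tilde A+\tilde X)\ge d/\sqrt k$. Since $j!\le k^j$ for $j\le k$,
$$\Phi(\tilde A)\le\prod_j\big(s_j(\tilde A)^2+k\big)\le\prod_j\big(s_j(\tilde A+\tilde X)+\|X\|+\sqrt k\big)^2.$$
Dividing by $\prod_js_j(\tilde A+\tilde X)^2$ gives (3). ∎

## 3. Estimates for one factor

As $r\downarrow0$, $Q(\xi,r)$ decreases to the largest mass of an atom of $\xi$. This limit is less than $1$, and it is $0$ if there are no atoms.

**Lemma 8.** For $v\in\mathbb C^N\setminus\{0\}$ and $r>0$,
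$$Q\Big(\sum_jv_j\xi_j,r\Big)\le Cr\Big(\sum_j\min(|v_j|,r)^2\Big)^{-1/2}.$$

*Proof.* Choose $r_0\in(0,1]$ and $q>0$ with $Q(\xi,2r_0)\le1-2q$. For $v_j\ne0$, at least one of $\operatorname{Re}(v_j\xi_j)$ and $\operatorname{Im}(v_j\xi_j)$ satisfies $Q(\cdot,r_0|v_j|)\le1-q$. Otherwise $\xi_j$ would lie in a square of side $2r_0$ with probability greater than $1-2q$.

One of the two resulting classes of indices carries at least half of $\sum_j\min(|v_j|,r)^2$. Apply (KR) to the corresponding real or imaginary part of the sum, with $r_j=r_0\min(|v_j|,r)$. ∎

**Lemma 9.** There are sequences $\epsilon_m\to0$ and $q_m\ge0$ with $\sum_mq_m<\infty$, depending only on the law of $\xi$, such that every $m$-factor $W$ satisfies the following.

(a) $\mathbb E|W-1|\le\epsilon_m$. If $\mathbb E|\xi|^4<\infty$, then $\mathbb E(W-1)^2\le C/m$.

(b) $\mathbb P(W\le1/64)\le C/m$. The bound improves to $C/m^2$ if $\mathbb E|\xi|^4<\infty$, and to $Ce^{-cm}$ if $\xi$ is subgaussian.

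(c) $\mathbb P(W\le N^{-3})\le q_m$, provided $N\ge4$.

(d) $\mathbb P(W\le r^2/2)\le2Q(\xi,\sqrt r)+Cr^{1/4}$ for $0<r\le1$.

*Proof.* (a) Put $H=B^*B$. Then $\operatorname{tr}H\le1$ and $\|H\|_{HS}^2\le1/m$, and
$$W-1=2\operatorname{Re}(b^*Bx)+\sum_{j\ne l}H_{jl}\bar\xi_j\xi_l+\sum_jH_{jj}(|\xi_j|^2-1).$$
The first two terms have second moments at most $4/m$ and $2/m$. The third has second moment at most $\mathbb E|\xi|^4/m$. Without a fourth moment, truncating $|\xi_j|^2$ at $m^{1/4}$ bounds the $L^1$ norm of the third term by
$$m^{-1/4}+2\,\mathbb E\big[|\xi|^2;\ |\xi|^2>m^{1/4}\big],$$
which tends to $0$.

(b) and (c). *Case I: $\|B\|_{HS}^2\ge1/2$.* We show that $\mathbb P(W\le1/64)\le Ce^{-cm}$, which gives both claims. The argument follows [15, Proposition 5.1].

Fix $\tau$ such that $\mathbb P(|\xi|\le\tau)\ge1/2$ and $\operatorname{Var}(\xi\mid|\xi|\le\tau)\ge1/2$. Put $I=\{j:|\xi_j|\le\tau\}$. Since $H_{jj}\le1/m$ and $\operatorname{tr}H\ge1/2$, Hoeffding's inequality gives
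$$\sum_{j\in I}H_{jj}\ge\tfrac14\operatorname{tr}H\ge\tfrac18$$
with probability at least $1-e^{-m/16}$.

Condition on such an $I$ and on $(\xi_j)_{j\notin I}$. Then $g=\sqrt W$ is a convex $m^{-1/2}$-Lipschitz function of independent variables bounded by $\tau$, and $\mathbb Eg^2\ge\frac12\sum_{j\in I}H_{jj}\ge1/16$. By (T), $1/4\le\|g\|_{L^2}\le\operatorname{med}g+Cm^{-1/2}$. A second use of (T) gives $\mathbb P(g\le1/8)\le Ce^{-cm}$.

*Case II: $\|b\|^2\ge1/2$.* Put $w=\sqrt m\,\|b\|$ and
$$S=\sqrt m\,b^*Bx/\|b\|=\sum_jv_j\xi_j,\qquad\|v\|\le1.$$
Projecting on $b$ gives $\sqrt{mW}\ge|w+S|$. Thus $W\le1/64$ implies $|S|>\sqrt m/2$. Now (b) follows from the second-moment, fourth-moment or subgaussian tail bound for $S$.

For (c), put $r=1/N$ and $t=\sqrt m/16$. The event $W\le N^{-3}$ implies both $|w+S|\le r$ and $|S|>8t$. Order the coordinates by decreasing $|v_j|$, so that $|v_j|\le j^{-1/2}$, and let $K=\#\{j:|v_j|\ge r\}$. Split $S=S_1+S_2$ into odd and even indices. By Lemma 8, $Q(S_l,r)\le C/\sqrt{K+1}$ for $l=1,2$; this is trivial if $K\le1$. Since $S_1$ and $S_2$ are independent,
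$$\mathbb P(W\le N^{-3})\le\frac C{\sqrt{K+1}}\sum_{l=1,2}\mathbb P(|S_l|>4t).$$

We now use Hoffmann-Jørgensen's stopping argument. Suppose that $|S_l|>4t$ and all its summands have modulus at most $t$. The first partial sum of modulus greater than $t$ then has modulus at most $2t$, so the sum of the remaining terms has modulus greater than $2t$. By independence and the inequalities of Kolmogorov and Chebyshev, this has probability at most $t^{-4}$. Hence
$$\mathbb P(|S_l|>4t)\le t^{-4}+\sum_j\mathbb P(|v_j\xi|>t)\le t^{-4}+\sum_{j\le K}\mathbb P(|\xi|^2>jt^2)+\frac{Nr^2}{t^2}.$$
As $Nr^2\le1/m$, we obtain
$$\mathbb P(W\le N^{-3})\le\frac C{m^2}+C\sum_{j\ge1}j^{-1/2}\,\mathbb P(256|\xi|^2>jm).$$
This is summable in $m$, because $\sum_{m\ge1}\mathbb P(256|\xi|^2>jm)\le256/j$.

(d) We may assume $r\le1/16$. First let $\beta\in\mathbb C$ and $S=\sum v_j\xi_j$ with $|\beta|^2+\|v\|^2=1$. We claim that
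$$\mathbb P(|\beta+S|\le r)\le Q(\xi,\sqrt r)+Cr^{1/4}.$$
There are three cases.

* If some $|v_j|\ge\sqrt r$, condition on the other coordinates to get the bound $Q(\xi,\sqrt r)$.
* If all $|v_j|<\sqrt r$ and $\|v\|\ge r^{1/4}$, Lemma 8 gives $Q(S,\sqrt r)\le Cr^{1/4}$.
* If $\|v\|<r^{1/4}$, then $|\beta|\ge\sqrt3/2$. The event forces $|S|\ge1/2$, which has probability at most $4\sqrt r$.

Now write $W$ coordinate by coordinate as a convex combination $\sum_l\pi_l|\beta_l+S_l|^2$ of such normalized variables. If $W\le r^2/2$, then $\sum_l\pi_l\mathbf 1\{|\beta_l+S_l|\le r\}\ge1/2$. Markov's inequality finishes the proof. ∎

**Lemma 10.** For fixed $k\ge1$ and $\varepsilon>0$, the factors of Proposition 7 satisfy
$$\limsup_{N\to\infty}\ \sup_A\ \mathbb P\Big(\prod_{m>k}W_m<e^{-\varepsilon N}\Big)\le\sum_{m>k}q_m.$$

*Proof.* Outside an event of probability at most $\sum_{m>k}q_m$, we have $W_m>N^{-3}$ for all $m>k$. In that case
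$$-\sum_{m>k}\log W_m\le\sum_{m=1}^N\Big(64|W_m-1|+3\log N\cdot\mathbf 1\{W_m\le1/64\}\Big).$$
The right side has mean at most $64\sum_{m\le N}\epsilon_m+C\log^2N=o(N)$. Apply Markov's inequality. ∎

## 4. Proof of Theorem 3

### Potentials

By Lemma 5, $\exp(2NU_{M,\sigma}(z))=\mathbb E|\det(Y-z)|^2$. This is a strictly positive finite sum of squared moduli of polynomials in $z$. So $U_{M,\sigma}$ is smooth and subharmonic.

For large $z$ we have $U_{M,\sigma}(z)=\log|z|+g(1/z)$, where $g(w)=\frac1{2N}\log\mathbb E|\det(I-wY)|^2$ is smooth near $0$ and $g(0)=0$. Hence $\nu=\nu_{M,\sigma}$ has density $O(|z|^{-4})$, and it has mass one by Green's formula. The function $U_{M,\sigma}-U_\nu$ is harmonic and vanishes at infinity, so $U_{M,\sigma}=U_\nu$.

Put $\delta=\sigma/\sqrt N$ and $A_z=(M-z)/\delta$. Then, for $f\in C_c^2(\mathbb C)$,
$$h(z):=U_{L_Y}(z)-U_{M,\sigma}(z)=\frac{\log\rho(A_z)}{2N},\qquad\int f\,d(L_Y-\nu)=\frac1{2\pi}\int h\,\Delta f.\tag{4}$$
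Since $\mathbb E\rho(A)=1$, we always have
$$\mathbb P(\log\rho(A)>s)\le e^{-s}.\tag{5}$$
Below, $|E|$ denotes the area of a set $E\subset\mathbb C$.

**Lemma 11.** Let $D$ be a disc, $0<\varepsilon\le1$, and $E_\varepsilon=\{z\in D:|h(z)|>\varepsilon\}$. If $|E_\varepsilon|\le|D|/2$, then
$$\int_D|h|\le\varepsilon|D|+C_D|E_\varepsilon|^{1/2},$$
where $C_D$ depends only on $D$.

*Proof.* The functions $z\mapsto\log|z-w|-\log(1+|w|)$ are bounded in $L^2(D)$, uniformly in $w\in\mathbb C$. Since $h$ is the difference of the potentials of two probability measures, $\|h-h_0\|_{L^2(D)}\le C_D$ for some number $h_0$. Since $|h|\le1$ on at least half of $D$, we get $|h_0|\le C_D$, and so $\|h\|_{L^2(D)}\le C_D$. Apply the Cauchy–Schwarz inequality on $E_\varepsilon$. ∎

### Part (a)

Fix $k$. Since $Q(\xi,r)\to0$ as $r\to0$, Lemma 9(d) gives
$$\mathbb P\Big(\prod_{m\le k}W_m<e^{-\varepsilon N}\Big)\le\sum_{m\le k}\mathbb P(W_m<e^{-\varepsilon N/k})\to0,$$
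uniformly in $A$. Combine this with Lemma 10 and (5), and let $k\to\infty$. ∎

### Part (b)

For $0<p\le1$ and $w\ge0$, Taylor's formula gives
$$w^{-p}\mathbf 1\{w>1/64\}\le1-p(w-1)+C(w-1)^2.$$
So if $\mathbb E|\xi|^4<\infty$, Lemma 9(a) shows that every $m$-factor satisfies
$$\mathbb E[W^{-p};\,W>1/64]\le1+C/m.\tag{6}$$
By Lemma 9(d) and the hypothesis on $Q$, there is $p\in(0,1]$, depending only on $\xi$, with $\mathbb EW^{-2p}\le C$. The Cauchy–Schwarz inequality and Lemma 9(b) then give $\mathbb E[W^{-p};\,W\le1/64]\le C/m$.

Thus $\mathbb EW^{-p}\le1+C/m$. Proposition 7 yields $\mathbb E\rho(A)^{-p}\le\prod_{m\le N}(1+C/m)$. Also $\mathbb E\rho(A)^p\le1$. Therefore
$$\mathbb E\,e^{p|\log\rho(A)|}\le N^C\qquad\text{for all }A\text{ and all }N\ge2.$$
By (4) and Jensen's inequality for the probability density $|\Delta f|/\|\Delta f\|_{L^1}$,
$$\mathbb E\exp\Big(\frac{4\pi pN}{\|\Delta f\|_{L^1}}\Big|\int f\,d(L_Y-\nu)\Big|\Big)\le N^C.$$
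Markov's inequality gives both assertions. ∎

The order $\log N$ in the determinant bound is optimal. For $A=0$ and complex Gaussian entries, the $mW_m$ are independent Gamma$(m)$ variables. So $\log\rho(0)$ has mean $-\frac12\log N+O(1)$ and variance $O(\log N)$.

### Part (c)

Here constants may depend on $a$ and $D$. Fix $z\in D$. For large $N$ we have $\|A_z\|\le N^{2a+1}$. Apply Proposition 7 to $A_z$ with $k=\lceil C_1\log N\rceil$. If $C_1$ and $C$ are large enough, each of the following fails with probability $O(N^{-a-3})$.

* All $W_m$ with $m>k$ exceed $1/64$. This is Lemma 9(b).
* $\prod_{m>k}W_m^{-1}\mathbf 1\{W_m>1/64\}\le N^C$. This follows from (6) with $p=1$ and Markov's inequality.
* $\|X\|\le N^C$ and $\rho(A_z)\le N^C$. These follow from Markov's inequality.
* $\min_id_i\ge s_{\min}(A_z+X)\ge N^{-C}$. This is (TV).

When all of them hold, (3) gives $|\log\rho(A_z)|\le C\log^2N$.

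Take $\varepsilon=C\log^2N/N$. By Fubini's theorem, $\mathbb E|E_\varepsilon|=O(N^{-a-3})$. So for large $N$, $|E_\varepsilon|\le N^{-2}$ with probability at least $1-N^{-a}$. On that event Lemma 11 gives $\int_D|h|\le C\log^2N/N$. Conclude by (4). ∎

## 5. Proof of Theorem 1(a)

It suffices to show that, for every disc $D$ and every $\varepsilon\in(0,1]$,
$$\mathbb E|E_\varepsilon|=\int_D\mathbb P\big(|\log\rho(A_z)|>2\varepsilon N\big)\,dz\to0.\tag{7}$$
Indeed, Lemma 11 then gives the $L^1(D)$ convergence. The statement for $f\in C_c^2$ follows from (4), and it extends to $C_c$ by uniform approximation.

If $\xi$ has no atoms, (7) follows from Theorem 3(a). So assume (2).

Fix integers $k,K\ge1$, and put
$$\eta=e^{-\varepsilon N/(4k)},\qquad\Lambda=1+\|M\|+\sigma N^2+\sup_{z\in D}|z|=e^{o(N)}.$$
The event $\Omega=\{\|X\|\le N^2\}$ has probability at least $1-N^{-2}$. On $\Omega$ we have $\|Y-z\|\le\Lambda$ for all $z\in D$. Also $\delta\le\Lambda$.

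Fix $z\in D$ and apply Proposition 7 to $A_z$. By (3), for large $N$ and on $\Omega$,
$$\prod_{m\le k}W_m<e^{-\varepsilon N}\quad\Longrightarrow\quad d_i<\eta\ \text{ for some }i\in R_k.\tag{8}$$

Let $y_1,\dots,y_N$ be the rows of $A_z+X=(Y-z)/\delta$. For each $i$, choose a unit column vector $v^{(i)}$, as a measurable function of $(y_j)_{j\ne i}$, such that $y_jv^{(i)}=0$ for all $j\ne i$. Then $|y_iv^{(i)}|\le d_i$. Call a vector *spread* if at least $K$ of its coordinates have modulus at least $\eta$.

**Spread vectors.** The event $\{i\in R_k\}$ is determined by the rows other than row $i$, because a row is not inspected before it is selected. Condition on those rows and apply Lemma 8 with $r=\eta$. This gives
$$\mathbb P\big(\exists i\in R_k:\ v^{(i)}\text{ is spread and }d_i<\eta\big)\le\sum_i\mathbb P(i\in R_k)\frac C{\sqrt K}=\frac{Ck}{\sqrt K}.\tag{9}$$

**Other vectors.** Suppose that $\Omega$ holds, that $d_i<\eta$, and that $v=v^{(i)}$ is not spread. Then $\|(Y-z)v\|=\delta|y_iv|\le\Lambda\eta$.

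Choose a set $I$ of $K$ indices containing every $j$ with $|v_j|\ge\eta$. Let $v_I$ be $v$ with its coordinates outside $I$ set to zero. For large $N$,
$$\|v-v_I\|\le\sqrt N\eta\le\tfrac12,\qquad\|(Y-z)v_I\|\le2\Lambda\sqrt N\eta.$$
Hence the principal submatrix $Y_{I,I}$ satisfies $s_{\min}(Y_{I,I}-z)\le4\Lambda\sqrt N\eta$, and so
$$|\det(Y_{I,I}-z)|\le4\sqrt N\eta\,\Lambda^K.$$
Thus $z$ belongs to the set $\mathcal S(Y)$ of points within distance $\Lambda(4\sqrt N\eta)^{1/K}$ of an eigenvalue of some $K\times K$ principal submatrix of $Y$. This set does not depend on $z$. For every realization of $Y$,
$$|\mathcal S(Y)|\le\pi KN^K\Lambda^2(4\sqrt N\eta)^{2/K}=\exp\Big(-\frac{\varepsilon N}{2kK}+o(N)\Big).$$
By Fubini's theorem, $\int_D\mathbb P(z\in\mathcal S(Y))\,dz\to0$.

Combining this with (5), (8), (9) and Lemma 10, we get
$$\limsup_{N\to\infty}\mathbb E|E_\varepsilon|\le|D|\Big(\sum_{m>k}q_m+\frac{Ck}{\sqrt K}\Big).$$
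Let $K\to\infty$ and then $k\to\infty$. This proves (7). ∎

## 6. Small noise and Jordan matrices

### Proof of Theorem 1(b)

Let $0<\sigma<1$, and put $\varphi_M(z)=\frac1N\#\{j:s_j(M-z)\le\sqrt\sigma\}$. For every $0<u\le1$,
$$T_{M,\sigma}-\frac u2-\frac{\varphi_M}2\log\frac1u\ \le\ U_{M,\sigma}\ \le\ V_{M,\sigma}\ \le\ T_{M,\sigma}+\frac{\sigma+\varphi_M}2.\tag{10}$$
The three inequalities are proved as follows.

* For the first, restrict the integral defining $U_{M,\sigma}$ to $t\ge uN$. We always have $s^2+u\sigma^2\ge u\max(s,\sigma)^2$, and the factor $u$ on the right can be omitted if $s>\sqrt\sigma$.
* The second follows by expanding in powers of $t$ and using $j!\le N^j$.
* For the third, the ratio $(s^2+\sigma^2)/\max(s,\sigma)^2$ is at most $2$, and is at most $1+\sigma$ if $s>\sqrt\sigma$.

Next put $\ell(M)=\frac1N\sum_j\log(1+s_j(M))$. Then
$$\frac1N\log|\det(M-z)|\le-\frac{\varphi_M(z)}2\log\frac1\sigma+\ell(M)+\log(1+|z|).$$
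The integral of the left side over $D$ is at least $-\pi/2$, since $\int_D\log|z-w|\,dz\ge-\pi/2$ for every $w$. Therefore
$$\int_D\varphi_M\le\frac{C_D(1+\ell(M))}{\log(1/\sigma)}.\tag{11}$$
This tends to $0$ by hypothesis. Integrate (10) over $D$, let $N\to\infty$, and then let $u\to0$. It follows that $U_{M,\sigma}$, $V_{M,\sigma}$ and $T_{M,\sigma}$ differ by $o(1)$ in $L^1(D)$. ∎

### Proof of Corollary 2

The potential of the measure (1) is
$$G_\sigma(z)=\sum_i\frac{n_i}N\log\max\big(|z-c_i|,\sigma^{1/n_i}\big).$$
By Theorem 1(a), it suffices to prove that $U_{M,\sigma}-G_\sigma\to0$ in $L^1(D)$ for every disc $D$.

*Step 1: $\|V_{\mathcal J,\sigma}-G_\sigma\|_{L^1(D)}\to0$ as $\sigma\to0$, uniformly over all Jordan matrices $\mathcal J$.*

Both functions are weighted averages over the blocks, so consider one block. Put $x=|z|^2$ and $F_n=\det((J_n-z)^*(J_n-z)+\sigma^2)$. The matrix $J_n-z$ has a minor of order $n-1$ equal to $1$, so the Cauchy–Binet formula gives $F_n\ge\max(x^n,\sigma^2)$.

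The matrix defining $F_n$ is tridiagonal, so
$$F_0=1,\qquad F_1=x+\sigma^2,\qquad F_n=(1+x+\sigma^2)F_{n-1}-xF_{n-2}.$$
Let $\lambda_-<\lambda_+$ be the roots of $(\lambda-1)(\lambda-x)=\sigma^2\lambda$. Then
$$F_n=\theta\lambda_+^n+(1-\theta)\lambda_-^n,\qquad\theta=\frac{\lambda_+-1}{\lambda_+-\lambda_-}\in(0,1).$$
We have $0\le\lambda_-\le\min(1,x)$ and $\lambda_+\ge\max(1,x)$. The inequality $(\lambda_+-\max(1,x))^2\le\sigma^2\lambda_+$ gives $\lambda_+\le(1+\sigma)^2\max(1,x)$. Also $(\lambda_+-1)(1-\lambda_-)=\sigma^2$, so $\theta\le\sigma^2/(1-x)^2$ when $x<1$. Hence
$$0\le\frac{\log F_n}{2n}-\log\max(|z|,\sigma^{1/n})\le\sigma+\frac{\mathbf 1\{x<1\}}{2n}\log\Big(1+\frac{\min(1,\sigma^2x^{-n})}{(1-x)^2}\Big).$$
The integral of the last term over $\mathbb C$ is at most $C/n$. For each fixed $n$ it tends to $0$ with $\sigma$, by dominated convergence. So it tends to $0$ uniformly in $n$. Translating by $c_i$ and averaging proves Step 1.

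*Step 2: the same holds with $U_{\mathcal J,\sigma}$ in place of $V_{\mathcal J,\sigma}$.*

The function $\varphi_{\mathcal J}$ is also a weighted average over the blocks. A block with $\operatorname{dist}(c_i,D)\ge2$ contributes nothing on $D$. The other blocks have norm at most $C_D$. Applying (11) to each of them gives $\int_D\varphi_{\mathcal J}\le C_D/\log(1/\sigma)$. Now use (10).

*Step 3: conjugation.*

The matrices $M-z$ and $\mathcal J-z$ have the same determinant, and their corresponding singular values differ by a factor of at most $\kappa$. For $z$ outside the spectrum,
$$\prod_j\Big(s_j(M-z)^2+\frac{\sigma^2t}N\Big)=|\det(\mathcal J-z)|^2\prod_j\Big(1+\frac{\sigma^2t}{Ns_j(M-z)^2}\Big).$$
Therefore $U_{\mathcal J,\sigma/\kappa}\le U_{M,\sigma}\le U_{\mathcal J,\kappa\sigma}$. Clearly also $G_{\sigma/\kappa}\le G_\sigma\le G_{\kappa\sigma}$.

Write $\kappa=\sigma^{-\beta}$, where $\beta\to0$. Then $\kappa\sigma\to0$, so Step 2 applies at both noise levels $\sigma/\kappa$ and $\kappa\sigma$. For $r\le r'$,
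$$\int_{\mathbb C}\big[\log\max(|z|,r')-\log\max(|z|,r)\big]\,dz=\frac\pi2(r'^2-r^2).$$
Hence
$$\|G_{\kappa\sigma}-G_{\sigma/\kappa}\|_{L^1(\mathbb C)}\le\frac\pi2\sup_{0\le r\le1}\big(r^{2-2\beta}-r^{2+2\beta}\big)\to0.$$
This completes the proof. ∎

## 7. Sharpness

### Proof of Proposition 4

Let $\mathbb P(\xi=a)=\pi_0$, and let $E_{N1}$ be the matrix unit in the lower left corner. Put
$$\Lambda=e^{\varepsilon N},\qquad\delta=\Lambda^{1-N},\qquad\sigma_N=\sqrt N\delta,\qquad M_N=\Lambda J_N-\delta aE_{N1}.$$
Then $\|M_N\|=\Lambda$ for large $N$. Let $\beta=X_{N1}-a$; its law does not depend on $N$.

For $0<r\le\Lambda$, conjugation by $\operatorname{diag}((\Lambda/r)^j)_{j\le N}$ multiplies the $(i,j)$ entry of $Y_N$ by $(\Lambda/r)^{i-j}$. Outside the lower left corner, $i-j\le N-2$. So $Y_N$ is similar to
$$rJ_N+\beta r^{1-N}E_{N1}+R,\qquad\|R\|\le\Lambda^{-1}r^{2-N}\|X\|_{HS}.$$

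On $\{\beta=0\}$, take $r=e^{-\varepsilon/2}$. Then $\|R\|\to0$ in probability, and the spectral radius is at most $r+\|R\|$.

On $\{\beta\ne0\}$, take $r=|\beta|^{1/N}$, which tends to $1$ in probability. The first two terms then form $r$ times a unitary matrix, and $\|R\|\le\Lambda^{-1}r^2|\beta|^{-1}\|X\|_{HS}\to0$ in probability. Every eigenvalue has modulus within $\|R\|$ of $r$. ∎

### The other hypotheses

Theorem 3(a) fails for every law with an atom $a$. Take $A=\operatorname{diag}(-a,t,\dots,t)$ and let $t\to\infty$ with $N$ fixed. Then $\Phi(A)\ge t^{2N-2}$, whereas $\det(A+X)=O(t^{N-2})$ on $\{X_{11}=a\}$.

In Corollary 2, the condition on $\kappa_N$ cannot be relaxed to $\kappa_N\le\sigma_N^{-\varepsilon}$ for any fixed $\varepsilon>0$. Take $\sigma=1/N$, and let $\mathcal J$ consist of nilpotent blocks of size $n=\lceil\log N\rceil$ and at most one smaller block. Then $\mu_N\to m_{0,1/e}$. The matrix $M=e^{-\varepsilon}\mathcal J$ is diagonally similar to $\mathcal J$ with $\kappa=e^{\varepsilon(n-1)}\le\sigma^{-\varepsilon}$. But Corollary 2, applied to $e^{\varepsilon}Y$, shows that $L_Y\to m_{0,e^{-1-\varepsilon}}$.
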